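\documentclass[12pt]{article}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}

\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\intr}{int}
\newcommand{\mr}{\mathring}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{mainthm}{Theorem \ref{main}}
\newtheorem*{maincor}{Corollary \ref{flow}}

\begin{document}

\title{One branched surface for each face of the Thurston norm ball}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a closed hyperbolic 3-manifold and let $\sigma$ be any face of its Thurston norm ball, fibered or not. We construct a single oriented branched surface which carries, up to isotopy, every taut surface whose class lies in the cone over $\sigma$, and which carries nothing else except tori. Thus compressible tori, which are known to be unavoidable, are the only obstruction in Oertel's 1986 question.
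\end{abstract}

\section{Introduction}

Let $M$ be a closed oriented hyperbolic 3-manifold and let $\sigma$ be a closed face of the unit ball of the Thurston norm. Oertel \cite{Oe} proved that finitely many taut branched surfaces suffice to carry a representative of each integral class in $\cone(\sigma)$, and asked whether one is enough. Sterba-Boatwright \cite{SB} found a face for which any single branched surface carrying norm-minimizing representatives of all these classes also carries a compressible torus. We show that nothing else can go wrong. Moreover, one branched surface accounts for all the isotopy classes of taut surfaces over $\sigma$.

\begin{mainthm}[Main Theorem]
For every closed face $\sigma$ there is an oriented branched surface $B_\sigma\subset M$ such that
\begin{enumerate}
\item every taut surface with class in $\cone(\sigma)$ is isotopic to a surface carried by $B_\sigma$, and
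\item every surface carried by $B_\sigma$ is a disjoint union of tori and a taut surface with class in $\cone(\sigma)$, either of which may be empty.
\end{enumerate}
\end{mainthm}

The definitions are recalled in Section \ref{background}. By Sterba-Boatwright's example, the tori in (2) cannot be omitted.

Earlier positive results begin with a flow on $M$, or with its combinatorial counterpart. Mosher \cite{Mo} and Landry \cite{La18} produced taut branched surfaces spanning fibered faces, under conditions on the singular orbits of the suspension flow. Landry \cite{La22} then passed from homology to isotopy: if a face is determined by a veering triangulation with at least three prongs at each filling, that triangulation carries exactly the taut surfaces over the face. Landry, Minsky and Taylor \cite{LMT} extended this to pseudo-Anosov flows without perfect fits on manifolds with boundary. The main theorem reaches the same kind of conclusion with no hypothesis on the face. It also supplies a flow.

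\begin{maincor}
For every top-dimensional face $\sigma$ there is a nonsingular flow on $M$ with the following property. A surface without torus components is isotopic to one positively transverse to the flow if and only if it is taut and its class lies in $\cone(\sigma)$.
\end{maincor}

We do not claim that this flow is pseudo-Anosov. We also do not treat manifolds with boundary, or decide for which faces the tori can be avoided.

Our method is to find a fibered face in another manifold. Using the guts of Agol and Zhang \cite{AZ}, we remove from $M$ some pieces that the taut surfaces over $\sigma$ can avoid, and some solid tori that they meet only in annuli. What remains fibers over the circle except along finitely many boundary circles. These circles may be nullhomologous, and then no perturbation of the fibration removes them. The main step is to find arcs which \emph{every} taut surface over $\sigma$ crosses positively. After drilling the arcs and doubling, the circles become homologically nontrivial and we obtain a fibered hyperbolic manifold. There we apply \cite{LMT}, and then cut the double in half again.

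The Euler class count we use is Thurston's \cite{Th}. Reaching a fibered face by a perturbation that is nontrivial on the guts is the idea behind Agol's fibering criterion \cite{Ag08}. Twisted doubles are used to produce fibered manifolds, in a different setting, in \cite{LMT2}.

\section{Background}\label{background}

\subsection{Notation}

Throughout, $M$ and $\sigma$ are as above and $C=\cone(\sigma)$. Homology has real coefficients. Surfaces are compact, properly embedded and co\"oriented. Since $M$ is hyperbolic, an embedded torus containing a curve that is essential in $M$ bounds a solid torus.

We use the following standard fact \cite[Proposition 5.4]{Wa}, \cite[Proposition 19.1]{Jo}. Let $Z,Z'$ be transverse essential surfaces with disjoint boundaries in an irreducible manifold $X$. A \textbf{product region} between them is a copy of $K\times I$ with $K\times0\subset Z$, with $K\times1\subset Z'$, and with interior disjoint from $Z\cup Z'$. Each annulus of $\partial K\times I$ either lies in $\partial X$ or is collapsed to a curve of $Z\cap Z'$. If $Z$ meets $Z'$ but can be isotoped off it, there is a product region with at least one collapsed annulus. If $Z$ is isotopic to $Z'$, an isotopy can be made by pushing across product regions.

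\subsection{Thurston norm}

We write $x$ for the Thurston norm \cite{Th}. A surface is \textbf{taut} if it realizes $x$ in its class and no nonempty union of its components is nullhomologous. Taut surfaces are incompressible.

Suppose that a compact oriented manifold $X$ has a nonsingular closed 1-form whose restriction to $\partial X$ is also nonsingular. Then $X$ fibers over the circle \cite{Ti}. Let $e_X$ be the Euler class of the kernel of the form, relative to the section tangent to $\partial X$. If $x$ is nonzero then $-e_X\le x$, with equality exactly on the closed cone over a fibered face \cite{Th}. Consequently,
\begin{equation}\label{eulertaut}
\parbox{0.84\linewidth}{if every component of $Z\subset X$ has negative Euler characteristic and $\chi(Z)=e_X(Z)$, then $Z$ is taut and $[Z]$ lies in this cone.}
\end{equation}

The next lemma is a familiar cut-and-paste argument; compare \cite{Oe,Th}.

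\begin{lemma}\label{sum}
Let $\sigma$ be top-dimensional, let $z\in\intr C$ be integral, and let $S$ be taut with $[S]\in C$. For large $n$ there is a taut surface $S'$ with $[S']=nz-[S]\in C$ such that the curves of $S\cap S'$ are essential in both surfaces and the oriented sum $F=S+S'$ is taut.
\end{lemma}

\begin{proof}
Choose a taut representative $S'$ of $nz-[S]\in C$ that meets $S$ in as few curves as possible. These curves are essential in both surfaces, so $F$ has no sphere components. Also $-\chi(F)=x([F])$, since $x$ is linear on $C$.

A nullhomologous union of components of $F$ must therefore consist of tori, each bounding a solid torus. An innermost such solid torus is a component of $M\setminus F$. Its boundary is $A\cup A'$, where $A\subset S$ and $A'\subset S'$ are unions of annuli. Replace $A'$ in $S'$ by a copy of $A$ with reversed orientation, pushed out of the solid torus, and discard any tori. This gives a taut surface homologous to $S'$ that meets $S$ in fewer curves, a contradiction.
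\end{proof}

Each curve of $S\cap S'$ leaves an incompressible \textbf{trace annulus} joining two sheets of $F$. The surface $S$ is isotopic into any neighborhood of the union of $F$ and the trace annuli.

\subsection{Branched surfaces}

An oriented branched surface $B$ has a neighborhood foliated by oriented intervals. A surface is \textbf{carried} by $B$ if it lies in this neighborhood and is positively transverse to the intervals. Carried surfaces correspond to nonnegative integer weights on the sectors that satisfy the branch equations. A surface is \textbf{fully carried} if all its weights are positive. The \textbf{branched sum} of finitely many co\"oriented surfaces in general position is obtained by smoothing their union compatibly with the co\"orientations \cite{Mo,La18}. It carries all of their oriented sums.

We will verify part (2) of the main theorem as follows.

\begin{lemma}\label{calibration}
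Let $\sigma$ be top-dimensional, and let $e\in H^2(M)$ agree with $-x$ on $C$. Suppose that each component $Z'$ of a surface $Z$ satisfies $\chi(Z')=e(Z')$. Then $Z$ is a union of tori and a taut surface with class in $C$.
\end{lemma}

\begin{proof}
We have $-e\le x$, with equality exactly on $C$. Spheres are nullhomologous, so no component is a sphere. Hence any union $Z'$ of components satisfies $-\chi(Z')=-e(Z')\le x([Z'])\le-\chi(Z')$. So $Z'$ is norm-minimizing and $[Z']\in C$, and $Z'$ is nullhomologous only if it consists of tori.
\end{proof}

\subsection{Guts}

Let $z$ be a primitive integral class. A \textbf{facet surface} for $z$ is the union of a maximal collection of disjoint, nonparallel taut surfaces, each representing $z$. Cutting $M$ along a facet surface gives a manifold $N$ with boundary $\partial_-N\sqcup\partial_+N$.

The \textbf{window} of $N$ is its maximal product submanifold running from $\partial_-N$ to $\partial_+N$. Every disjoint family of incompressible annuli from $\partial_-N$ to $\partial_+N$ is isotopic into the window. The closure of the rest of $N$ is the \textbf{guts}. Its frontier consists of incompressible annuli. Each of its components is a taut sutured manifold \cite{Ga}, and so meets $\partial_-N$ and $\partial_+N$ in surfaces of equal Euler characteristic.

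\begin{theorem}[{Agol--Zhang \cite[Theorem 1.1 and Section 3]{AZ}}]\label{AZthm}
The guts of any two facet surfaces for $z$ are ambiently isotopic in $M$. If a component of $N$ contains an essential annulus with both boundary curves in $\partial_+N$, or both in $\partial_-N$, then the guts of that component is a solid torus.
\end{theorem}

In the second statement \cite{AZ} also allows other manifolds with torus boundary, but these cannot occur when $M$ is closed and hyperbolic.

Suppose that a component of the guts meets $\partial N$ in a surface with an annulus component. Pushing in that annulus together with the adjacent frontier annuli, and applying the theorem, shows that this component of the guts is a solid torus.

\subsection{Veering triangulations}\label{veering}

Let $X$ be a compact oriented 3-manifold with hyperbolic interior, whose boundary is a possibly empty union of tori, and fix a fibered face. Let $U$ be a neighborhood of $\partial X$ and of the singular orbits of the suspension flow. Its components are \textbf{solid} (solid tori) or \textbf{hollow} (copies of $T^2\times I$). The 2-skeleton of Agol's veering triangulation \cite{Ag11} is an oriented branched surface $\tau\subset X\setminus\intr U$.

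We need two properties of $\tau$ from \cite{La18}. First, every sector is crossed by a closed positive transversal in $X\setminus U$. Second, the train track $\partial\tau$ consists of parallel closed curves, the \textbf{ladderpoles}, joined by rungs which all cross in the same direction. Seifert fiber $U$ by circles of ladderpole slope, oriented to cross the rungs positively. Then a curve carried by $\partial\tau$ is either a ladderpole or can be made positively transverse to the fibers.

A surface $Z$ is \textbf{relatively carried} if $Z\setminus U$ is carried by $\tau$, and each component of $Z\cap U$ is a meridian disk or an annulus with at most one boundary curve on $\partial X$.

\begin{theorem}[{Landry--Minsky--Taylor \cite[Theorems A and E]{LMT}}]\label{LMTthm}
A surface in $X$ is isotopic to a relatively carried surface if and only if it is taut and its class lies in the closed fibered cone.
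\end{theorem}

Here we have used that the suspension flow has no perfect fits, and that the closed fibered cone consists of the classes which are nonnegative on its closed orbits \cite{Fr}.

If $Z\setminus U$ is carried by $\tau$, we can replace $Z\cap U$ by disks and annuli to get a relatively carried surface homologous to $Z$. By Theorem \ref{LMTthm},
\begin{equation}\label{count}
e_X(Z)=\chi(Z\setminus U)+m(Z),
\end{equation}
where $m(Z)$ is the number of meridians in which $Z$ meets the boundaries of the solid components of $U$. If $Z$ is also taut with class in the fibered cone, then $\chi(Z\cap U)=m(Z)$. This forces $Z\cap U$ to consist of disks and annuli, so $Z$ is relatively carried.

\section{From an arbitrary face to a fibered face}

Until Section \ref{mainsection} we assume that $\sigma$ is top-dimensional. By a \textbf{$\sigma$-surface} we mean a taut surface with class in $C$.

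Fix a primitive class $z\in\intr C$ and a facet surface $\Sigma$ for $z$. Thicken $\Sigma$ to a \textbf{collar} $\Sigma\times[0,3]$, and let $N$ be the closure of the complement of the collar. Let $G$ be the union of the components of the guts that are not solid tori, and let $k$ be the union of the cores of those that are.

\subsection{Avoiding the guts}

\begin{lemma}\label{avoid}
Every $\sigma$-surface $S$ can be isotoped off $G\cup k$.
\end{lemma}

\begin{proof}
Take $F=S+S'$ as in Lemma \ref{sum}. Since $[F]=nz$, the surface $F$ is a disjoint union of $n$ taut surfaces representing $z$ \cite[Lemma 1]{Th}. So $F$ is a union of components of a surface $F^+$, which is a facet surface for $z$ with some parallel copies added.

Isotope $F^+\setminus F$ in $M\setminus F$ so that it cuts the trace annuli into incompressible annuli. Consider these annuli in the complementary components of $F^+$. By Theorem \ref{AZthm}, each essential one is isotopic into the window unless the guts of its component is a solid torus. In that case the annuli can be isotoped off the core.

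Let $K$ consist of the components of the guts of $F^+$ that are not solid tori, together with the cores of those that are. We conclude that $K$ can be isotoped, in the complement of $F^+$, off the trace annuli. It is then disjoint from an isotopic copy of $S$. By Theorem \ref{AZthm}, $K$ is isotopic to $G\cup k$.
\end{proof}

\subsection{Tubes, walls and ports}

Let $V$ be the union of the solid torus components of the guts and of thin collars, in the window, of the frontier annuli of $G$. It is Seifert fibered by circles parallel into $\Sigma$, which are essential in $M$. An annulus in which $V$ meets $\Sigma\times\{0\}$ or $\Sigma\times\{3\}$ is \textbf{free} if $V$ does not continue from it into $\Sigma\times(0,3)$. We enlarge $V$ by the following moves for as long as possible.

\begin{enumerate}[label=(\roman*)]
\item If a component of the part of the window or collar outside $V$ is a product over an annulus, add it to $V$.
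\item If a free annulus can be isotoped in $\Sigma$ off all the free annuli at the other end of the collar, extend it across the collar. Its far end can then be placed on $V$, on a nonperipheral annulus in $G\cap\partial N$, or in the window. In the last case, continue it across the window.
\end{enumerate}

The process stops, because $\Sigma$ and the base of the window contain only boundedly many disjoint nonparallel curves.

Each component of the final $V$ is a solid torus. Indeed, $M$ is not Seifert fibered, so each component lies in a solid torus bounded by one of its boundary tori. That solid torus contains no component of $G$. Any part of the window or collar inside it lies over an annulus, and so has been added by move (i). We call the components of $V$ \textbf{tubes}.

Finally, extend each free annulus at height $0$ up to height $1$, and each free annulus at height $3$ down to height $2$. The new ends are the \textbf{ports}. Those at height $1$ are \textbf{floor ports} and those at height $2$ are \textbf{ceiling ports}. We arrange that the projections to $\Sigma$ of the floor ports and the ceiling ports are in minimal position.

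Let $E$ be the closure of $M\setminus(G\cup V)$. The product structures of the collar and the window foliate $E$ by co\"oriented surfaces, the \textbf{levels}, defined by a closed 1-form $\omega$. The boundary of $E$ has a horizontal part
\[
R=(\text{the ports})\cup(G\cap E).
\]
The rest of $\partial E$ consists of annuli in $\partial V$ transverse to the levels, which we call \textbf{walls}. The top edge of a wall lies on a floor port or on $G$, and its bottom edge lies on a ceiling port or on $G$. In cross-section, $E$ has angle $3\pi/2$ along the edges of the ports and angle $\pi/2$ along the edges of $G\cap E$.

Let $L$ be the union of the levels at heights $1$ and $2$, including the ports. It cuts $E$ into products, which we call \textbf{blocks}. Those between heights $1$ and $2$ are the \textbf{middle blocks}. Since neither move applies, we have the following.

\begin{enumerate}[label=(P\arabic*)]
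\item\label{P1} Each level of a block is an essential subsurface of $\Sigma$ with negative Euler characteristic.
\item\label{P2} In the projection to $\Sigma$, every floor port crosses some ceiling port essentially, and every ceiling port crosses some floor port essentially.
\end{enumerate}

Let $\xi$ be the horizontal plane field on the collar and the window. It extends over the guts, because the top and bottom of each component have equal Euler characteristic. Let $e$ be its Euler class. Since $\Sigma$ is tangent to $\xi$, we have $e(z)=-x(z)$.

If the boundary of a surface $Z$ consists of level circles, we write $e(Z)$ for the Euler number of $\xi$ on $Z$ relative to the section tangent to $\partial Z$. The Seifert fibers give a section of $\xi$ over all of $\partial V$. So $e$ vanishes on every \textbf{saturated} surface in $V$, meaning a union of fibers, as such a surface is trivial in $H_2(V,\partial V)$.

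\subsection{Positioning a taut surface}

A tangency of a surface with a level is \textbf{positive} if the co\"orientations agree. A level circle in which a surface meets a wall is \textbf{positive} if the co\"orientation of the surface points up the wall.

\begin{proposition}\label{position}
We have $e=-x$ on $C$. Every $\sigma$-surface is isotopic to a surface $S$ such that
\begin{enumerate}[label=(\alph*)]
\item $S$ misses $G$ and the ports, and meets $V$ in saturated annuli;
\item all circles in which $S$ meets the walls are positive; and
\item all tangencies of $S\cap E$ with the levels are positive, so that $e(Z)=\chi(Z)$ for each component $Z$ of $S\cap E$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: general position.} By Lemma \ref{avoid}, assume that $S$ misses $G\cup k$. A tube disjoint from $G$ has a component of $k$ as a core, so we can push $S$ off it. Any other tube meets $G$ in saturated annuli which $S$ avoids. After we remove inessential circles, $S$ meets the boundary of such a tube in fibers.

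So we may assume that $S$ misses $G$ and the edges of the ports, and meets $V$ in saturated annuli. For now $S$ may meet the ports. Among such positions, minimize $(|S\cap L|,|S\cap\partial V|)$ lexicographically.

Then $S$ meets each block in an incompressible surface bounded by essential level curves. No component of $S\cap E$ is an annulus parallel into a wall. No piece in a block has nonempty boundary lying entirely in one end of the block. Such a piece would be parallel into that end \cite{Wa}, and an innermost one could be pushed through $L$, entering $V$ where it lies over a port.

Now apply the general position argument of Roussarie and Thurston \cite{Ro,Th} in each block. It makes each piece either a level, or a surface which is transverse to the levels along its boundary and has only saddle tangencies. (One can also take least area representatives for a product metric, on which the height is harmonic, and perturb.) Since there are no centers, all level curves of $S$ are essential.

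\emph{Step 2: the signs.} Each saddle contributes $-1$ to $\chi(S)$. It contributes $-1$ to $e(S)$ if it is positive and $+1$ if not. A level piece $Q$ contributes $\chi(Q)<0$ to $\chi(S)$ and $\pm\chi(Q)$ to $e(S)$, according to its sign. The annuli in $V$ contribute nothing. Hence $e(S)\ge\chi(S)$, with equality only if all tangencies are positive.

The same holds for a $\sigma$-surface $S'$ representing $nz-[S]$. But
\[
e(S)+e(S')=e(nz)=-x(nz)=\chi(S)+\chi(S').
\]
So equality holds for $S$. This proves (c), and shows that $e=-x$ on $C$.

\emph{Step 3: the walls.} When we pass upward through a positive saddle, the negative side of $S$ in the level is cut along an arc. Cutting an annulus in this way would create an inessential level curve. Therefore, as we move up,
\begin{equation}\label{persist}
\parbox{0.84\linewidth}{a level curve of $S$ takes part in no saddle as long as the adjacent region of the level on its negative side is an annulus.}
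\end{equation}
Moreover, by \ref{P2}, a level curve of $S$ parallel to a floor port cannot persist through the middle block above that port. It is parallel to no wall of the block, and at height $2$ it would have to meet an edge of a ceiling port.

Suppose that $c_1$ is a negative circle on a wall $w$. It does not bound a level piece, by (c). So its sheet of $S$ either rises or falls from it, and by symmetry we assume that it rises. Let $c_2,c_3,\dots$ be the circles above $c_1$ on $w$, in order. We claim that they are all negative, with rising sheets.

Assume this for $c_1,\dots,c_j$. By \eqref{persist}, the sheets of these circles run up parallel to $w$ without saddles as far as the height of $c_{j+1}$. None returns to $w$, since no component of $S\cap E$ is an annulus parallel into a wall. So the sheet of $c_{j+1}$ rises as well. If $c_{j+1}$ were positive, the sheets of $c_j$ and $c_{j+1}$ would cobound an annulus on the negative side of both. By \eqref{persist} they would persist to the top of $w$. They cannot run into $G$, so they would pass a floor port and persist through the middle block. This is impossible, and the claim follows.

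The same reasoning shows that the sheets of all the $c_i$ reach the top of $w$, which must therefore be a floor port. Slide the $c_i$ up onto that port. Treating falling sheets symmetrically, we remove all negative circles from the walls without creating tangencies.

\emph{Step 4: the ports.} Two adjacent circles of $S$ on a floor port cannot cobound an annulus on the negative side of both, since they would persist through the middle block. So the circles on a floor port are all co\"oriented toward a single complementary annulus of the port. Push them away from this annulus, over the edges of the port, and onto the two adjacent walls. There they are positive, and no tangencies are created. Ceiling ports are treated symmetrically.
\end{proof}

\subsection{Arcs which all the surfaces cross positively}

Write the union of the middle blocks as $Q\times[1,2]$. Let $a$ and $b$ be the multicurves in $Q$ formed by the cores of the floor ports and the ceiling ports. They are in minimal position. By \ref{P1} and \ref{P2}, no two curves of $a$ or $b$ are parallel. Put
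\[
d=(a\cap b)\times[1,2].
\]
This is a family of arcs, and every port contains an endpoint of one of them.

\begin{lemma}\label{arcs}
After a further isotopy of $M$ preserving $G$, the walls and the ports, the surface $S$ of Proposition \ref{position} meets $d$ only positively.
\end{lemma}

\begin{proof}
By (b) and (c), there is a vector field on $Q\times[1,2]$ which is tangent to the walls and positively transverse both to the levels and to $S$. Its flow defines a path in $\mathrm{Diff}_0(Q)$ from the identity to some map $g$. Each point of $g(a)\cap b$ is the end of a flow line from $a\times\{1\}$ to $b\times\{2\}$, and these flow lines meet $S$ positively. We may assume that $g(a)$ is transverse to $b$. We will show that some of these flow lines form a family isotopic to $d$, through arcs with endpoints on $a\times\{1\}$ and $b\times\{2\}$. Extending that isotopy proves the lemma.

Put $g(a)$ in minimal position with $b$ by removing bigons. This isotopy fixes the intersection points that survive, and we select the flow lines ending at those points. By uniqueness of minimal position \cite{FLP}, a further isotopy preserving $b$ moves the resulting multicurve to $a$. It slides the top endpoints of our arcs along $b$ to the points of $a\cap b$.

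Concatenating, we obtain a path in $\mathrm{Diff}_0(Q)$ from the identity to a map $h$ with $h(a)=a$. The map $h$ is also isotopic to the identity through maps preserving $a$. Since $\mathrm{Diff}_0(Q)$ is simply connected by \ref{P1}, the two paths are homotopic relative to their endpoints. So our arcs are isotopic, relative to their endpoints, into $a\times[1,2]$. There they can be straightened to $d$ by sliding their bottom endpoints along $a$.
\end{proof}

We add one more arc for each wall $w$ that has an edge on a port. Start with a path running up $w$. If its top endpoint is on a floor port, continue across the port to an arc of $d$ and then up that arc. If its bottom endpoint is on a ceiling port, continue downward in the same way.

Push this path slightly off $\partial E\cup d$, keeping its endpoints on $R$, to obtain an arc $\gamma_w$ transverse to the levels. The push sweeps out a disk $D_w$, which meets $w$ in a spanning arc and misses the other walls. We take the arcs $\gamma_w$ to be disjoint. The arcs of $d$ and the arcs $\gamma_w$ are the \textbf{strands}.

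A surface as in Lemma \ref{arcs} misses the ports, and it crosses the walls and $d$ positively. After a small isotopy it therefore crosses \emph{all} the strands positively. From now on we put each $\sigma$-surface in such a position.

\subsection{The double}

If the guts is empty, then $E=M$ is fibered by $\omega$. In that case set $X=\mr E=M$ and $\mr R=\emptyset$, write $\mr S=S$, and go on to Section \ref{return}. Assume now that the guts is nonempty.

A component of $E$ without ports is a product with both ends on $G$. It contains no strands, and a $\sigma$-surface meets it in positive levels up to isotopy. Set these components aside. Let $\mr E$ be the union of the remaining components, with open tubular neighborhoods of the strands removed. Write $\mr R=R\cap\mr E$ and $\mr S=S\cap\mr E$.

The rest of $\partial\mr E$ consists of annuli, which we call \textbf{sides}. They are the walls and the annuli around the strands. Every component of $\mr R$ has negative Euler characteristic, since all ports are punctured. All boundary circles of $\mr S$ are positive, and puncturing at a positive crossing lowers both $e$ and $\chi$ by one. Hence
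\begin{equation}\label{punctured}
e(\mr S)=\chi(\mr S).
\end{equation}

\begin{lemma}\label{annuli}
There is no incompressible torus in $\mr E$. Every incompressible annulus in $\mr E$ with boundary in the sides is parallel into a side.
\end{lemma}

\begin{proof}
Let $A$ be such a torus or annulus, isotoped to meet $L$ minimally. The strands are transverse to the levels, so $L$ cuts $\mr E$ into products over punctured surfaces. No piece of $A$ is parallel into an end of its block. The corresponding annulus of $L$ would contain no punctures, hence no ports, and we could push the piece through it. So either $A$ lies in one block and is parallel into a side, or $A$ can be made transverse to the levels. Assume the latter.

Suppose that $A$ is an annulus, and follow it upward from its lower boundary circle, which lies on a side $s$. Its level curves stay parallel to $s$. They cannot reach the top of $s$. If $s$ surrounds a strand or ends on $G$, they would run into $R$. If $s$ is a wall ending at a floor port, they would enter a middle block parallel to that port, and by \ref{P2} they could neither end there nor leave it. So $A$ ends on a side parallel to $s$ within a level. By \ref{P1} this side is $s$ itself, and $A$ is parallel into it.

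Suppose that $A$ is a torus. It contains a curve with positive intersection number with $\Sigma$, while its level curves have intersection number zero. If the level curves were essential in $M$, then $A$ would be $\pi_1$-injective in $M$, which is impossible. So they bound disks in the levels of $E$. These disks sweep out a solid torus disjoint from $R$. It contains no strand, because strands end on $R$. Hence $A$ is compressible in $\mr E$, a contradiction.
\end{proof}

In particular $\mr S$ has no annulus components. The two boundary circles of an annulus parallel into a side have opposite signs.

No component of $(\mr E,\mr R)$ is an $I$-bundle. If one were, its horizontal boundary would include a punctured port, and filling in the strands would give a solid torus. This contradicts \ref{P1}.

Take a second copy of $\mr E$, with its orientation and the co\"orientation of its levels reversed. Glue it to $\mr E$ along $\mr R$ by a diffeomorphism $\psi$ which preserves each component and is the identity near $\partial\mr R$. Call the result $X$. Each side doubles to a boundary torus of $X$. The manifold $X$ may be disconnected, and what follows applies to each component.

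\begin{proposition}\label{double}
For a suitable $\psi$, the manifold $X$ is hyperbolic and has a fibered face with the following properties.
\begin{enumerate}
\item If $Z\subset\mr E$ is bounded by level circles on the sides, then $e_X(Z)=e(Z)$.
\item The surface $\mr R$, and $\mr S$ for every $\sigma$-surface $S$, are taut in $X$ with classes in the closed fibered cone.
\end{enumerate}
\end{proposition}

\begin{proof}
On each component $Y$ of $\mr R$ other than a pair of pants, let $\psi$ be a high power of a pseudo-Anosov map. If $Y$ has at least two boundary components, choose this map to act trivially on $H_1(Y)$. For instance, use a pseudo-Anosov product of twists about two separating curves that fill $Y$. On a pair of pants let $\psi$ be the identity.

\emph{Fibering.} The two copies of $\omega$ fit together to give a closed 1-form $\omega_X$ on $X$. It is nonsingular, on $X$ and on $\partial X$, except along the edges of the ports. At such an edge the cross-section of $X$ has angle $3\pi$. We choose coordinates $(\zeta,s)$ there, with $\operatorname{Im}\zeta\ge0$ and $s\in S^1$, in which $\omega_X=d\operatorname{Re}(\zeta^3)$.

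Consider an edge of a port, and let $w$ be the wall containing it. The disk $D_w$ defines a class in $H^1(\mr E)$ with value $\pm1$ on this edge. A component of $\mr R$ meeting $D_w$ is punctured, so it has at least two boundary components. Thus $\psi$ preserves the restriction of this class to $\mr R$, and the class extends over $X$. So every edge of a port is nonzero in $H_1(X)$.

Choose a closed 1-form $\beta$ on $X$ with nonzero period on each of these edges. We may arrange that $\beta$ is a constant multiple of $ds$ near each. For small $\epsilon>0$, the form $\omega_X+\epsilon\beta$ is nonsingular on $X$ and on $\partial X$. Hence $X$ fibers.

Away from the edges of the ports, the kernel of this form is homotopic to $\ker\omega_X$ through plane fields transverse to $\partial X$. This proves (1). Push $\mr R$ into $\mr E$, bending it over the edges of the ports so that it ends on the walls. Its tangencies are positive, so $e_X(\mr R)=\chi(\mr R)$. Now (2) follows from \eqref{eulertaut} and \eqref{punctured}.

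\emph{Hyperbolicity.} Let $\Phi\subset\mr R$ be the subsurface in which the characteristic submanifold of $(\mr E,\mr R)$ meets $\mr R$ \cite{JS,Jo}. If a component $Y$ is not contained in $\Phi$ up to isotopy, the nonperipheral curves of $Y$ that lie in $\Phi$ form a bounded subset of its curve graph. We take the power defining $\psi$ high enough to move this subset off itself \cite{MM}.

Suppose instead that $Y\subset\Phi$. Then $Y$ is an end of an $I$-bundle $J$ in the characteristic submanifold. If the other end of $J$ were also a whole component of $\mr R$, Lemma \ref{annuli} would show that $J$ is a whole component of $\mr E$. We have excluded this. So the other end of $J$ is a proper subsurface of a component $Y'$, and $Y'$ is not contained in $\Phi$.

Let $T\subset X$ be an incompressible torus meeting $\mr R$ minimally. By Lemma \ref{annuli} it meets $\mr R$, which cuts it into annuli. A nonperipheral curve of $T\cap\mr R$ lies in $\Phi$ as seen from both halves of $X$. By the choice of $\psi$, it must lie in a component $Y\subset\Phi$. But then the adjacent annulus of $T$ runs through $J$ to a nonperipheral curve of $Y'$, which is impossible. So all curves of $T\cap\mr R$ are peripheral, and Lemma \ref{annuli} shows that $T$ is boundary parallel.

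Finally, $X$ is not Seifert fibered. If it were, the essential surface $\mr R$ would be horizontal and would cut $X$ into $I$-bundles. So the fibration has pseudo-Anosov monodromy and $X$ is hyperbolic.
\end{proof}

\subsection{Returning from the double}\label{return}

Let $\tau$ and $U$ be as in Section \ref{veering}, for this fibered face of $X$. By Theorem \ref{LMTthm}, we can move them by an ambient isotopy so that $\mr R$ is relatively carried. We fix this position once and for all.

\begin{lemma}\label{half}
For every $\sigma$-surface $S$, the surface $\mr S$ is isotopic in $\mr E$ to a relatively carried surface.
\end{lemma}

\begin{proof}
Suppose that a component of $\mr S$ is parallel in $X$ to a component of $\mr R$. No component of $X\setminus\mr R$ is a product, so it is parallel in $\mr E$ to a component of $\mr R$. The co\"orientations agree, since $e_X=\chi<0$ on both. Such components can be placed as relatively carried push-offs of $\mr R$. So we may assume that there are none.

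By Theorem \ref{LMTthm}, $\mr S$ is isotopic in $X$ to a relatively carried surface $Z$. An isotopy inside $U$ makes $\partial Z$ disjoint from $\partial\mr R$. Subject to these conditions, minimize $|Z\cap\mr R|$. If $Z$ meets $\mr R$, there is a product region between subsurfaces $K\subset Z$ and $K'\subset\mr R$ with a collapsed annulus. There are two cases.

Suppose that one of $K,K'$ is co\"oriented into the region and the other out of it. Replace $K$ by a push-off of $K'$. The new surface is isotopic to $Z$. Outside $U$ it is part of the oriented sum of two carried surfaces, so it is carried. By the remark after \eqref{count}, it is relatively carried. It meets $\mr R$ in fewer curves, a contradiction.

Otherwise $K\cup K'$, with its corners rounded, is a nullhomologous surface which is carried outside $U$. Every sector of $\tau$ has a closed positive transversal, so $K\cup K'\subset U$. The product region then lies in $U$ as well, and pushing $K$ across it gives the same contradiction.

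Thus $Z$ misses $\mr R$. Now isotope $Z$ to $\mr S$ by pushing across product regions. If one of these regions met $\mr R$, it would contain a whole component of $\mr R$, which would be parallel to a component of $\mr S$. So the isotopy takes place in the complement of $\mr R$.
\end{proof}

Next we extend the branched surface over $U$.

\begin{lemma}\label{caps}
There is an oriented branched surface $\mr B\subset\mr E$, disjoint from $\mr R$, such that
\begin{enumerate}
\item $\mr B$ meets each side in at most one circle, which is positive;
\item every $\mr S$ is isotopic in $\mr E$ to a surface carried by $\mr B$; and
\item every surface $Z$ carried by $\mr B$ satisfies $\chi(Z)=e(Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Outside $U$, split $\tau$ along $\mr R$ and keep the part in $\mr E$. Let $W$ be a component of $U\cap\mr E$, and let $t$ be the train track that we now have on $\partial W$.

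Recall that $U$ is Seifert fibered by circles of ladderpole slope. Up to isotopy, a relatively carried surface meets each component of $U$ either in saturated annuli or in a surface positively transverse to the fibers. In the second case the pieces are meridian disks, or annuli reaching $\partial X$. This applies in particular to $\mr R$, so we may assume that $W$ is a union of fibers or of intervals in fibers.

We choose a finite family of surfaces in $W$, with boundaries carried by $t$ or lying on a side.

First consider disjoint systems of saturated annuli with boundary on the ladderpoles of $t$ and on positive circles of a side. There are finitely many, up to isotopy and taking parallel copies. Include one representative of each.

Next suppose that some $\mr S$, positioned by Lemma \ref{half}, meets $W$ transversely to the fibers. If $W$ lies in a solid component of $U$, consider the integer weights on $t$ that are nullhomologous in $W$. If $W$ lies in a hollow component, consider all integer weights on $t$. In either case the nonnegative ones form a finitely generated monoid. For each generator include a surface that it bounds. This surface consists of transverse disks, of transverse annuli ending on positive circles of the side, or, for a nullhomologous sum of ladderpoles, of saturated annuli.

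Form the branched sum of this family, keeping the saturated members saturated. In a collar of $\partial W$, fold its boundary onto $t$, and onto a single circle of the side if $W$ meets one. Call the result $B_W$.

The co\"orientation of $B_W$ never points directly against the fibers. So its tangent plane field is homotopic to one transverse to the fibers, compatibly with the directions tangent to the boundary. The Euler characteristic of a carried surface is therefore a relative Euler number of this transverse plane field. It equals the number of meridians in the boundary if $W$ lies in a solid component of $U$, and it is zero otherwise. In particular, $B_W$ carries no spheres.

By construction, $B_W$ carries all the systems of saturated annuli that we need. Given a transverse piece of some $\mr S$, write its boundary weights as a sum of generators and take the corresponding carried surface. In the solid case this surface has the same $m$ boundary meridians and has Euler characteristic $m$. Apart from tori, which we discard, it consists of $m$ meridian disks. In the hollow case it is transverse to the fibers, so it consists of the same annuli.

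Let $\mr B$ be the union of the split copy of $\tau$ and all the $B_W$. Then (1) holds, and (2) follows from Lemma \ref{half}. For (3), we have just shown that $\chi(Z\cap U)=m(Z)$. So $\chi(Z)=e_X(Z)=e(Z)$, by \eqref{count} and Proposition \ref{double}(1).
\end{proof}

\subsection{Main theorem}\label{mainsection}

\begin{theorem}\label{main}
For every closed face $\sigma$ there is an oriented branched surface $B_\sigma\subset M$ such that
\begin{enumerate}
\item every taut surface with class in $\cone(\sigma)$ is isotopic to a surface carried by $B_\sigma$, and
\item every surface carried by $B_\sigma$ is a disjoint union of tori and a taut surface with class in $\cone(\sigma)$, either of which may be empty.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose first that $\sigma$ is top-dimensional. Start with $\mr B$. Cap each boundary circle around a strand with a disk crossing that strand. Add one level in each product component of $E$ that we set aside. The result meets each wall in at most one circle, which is positive.

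In each tube, consider the disjoint systems of saturated annuli whose oriented boundaries lie along these circles. The base orbifold of the tube is a disk with at most one cone point. So there are finitely many such systems, up to isotopy and taking parallel copies. Add the branched sum of one representative of each, keeping it saturated, and discard any sector that no closed carried surface uses. This is $B_\sigma$.

Let $S$ be a $\sigma$-surface, positioned as in Proposition \ref{position} and crossing the strands positively. By Lemma \ref{caps}, an isotopy in $\mr E$ makes $\mr S$ carried. This isotopy extends over $M$, preserving the order of the circles on each side. The rest of $S$ consists of positive disks crossing the strands, positive levels in the product components, and saturated annuli in the tubes. All of these are carried, which proves (1).

Now let $Z$ be any surface carried by $B_\sigma$. We have $\chi=e$ on $Z\cap\mr E$ by Lemma \ref{caps}. The same equality holds on the disks crossing the strands and on the levels in the product components. Both $\chi$ and $e$ vanish on the saturated surface $Z\cap V$. Hence $\chi(Z)=e(Z)$, and this applies to each component of $Z$. Since $e=-x$ on $C$ by Proposition \ref{position}, Lemma \ref{calibration} gives (2).

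For a general face $\sigma$, choose a top-dimensional face $\sigma'\supset\sigma$. Let $B_\sigma$ be the union of the sectors of $B_{\sigma'}$ used by carried surfaces with classes in $\cone(\sigma)$. Then (1) holds, and $B_\sigma$ fully carries a surface $Z_0$ with $[Z_0]\in\cone(\sigma)$. If $Z$ is carried by $B_\sigma$, the weights $nZ_0-Z$ are nonnegative for large $n$. So $[Z]$ and $n[Z_0]-[Z]$ both lie in $\cone(\sigma')$, and their sum lies in its face $\cone(\sigma)$. It follows that $[Z]\in\cone(\sigma)$, and (2) holds.
\end{proof}

In the terminology of \cite{La18}, $B_\sigma$ is an almost taut branched surface spanning $\sigma$. It is taut in Oertel's sense exactly when it carries no torus.

\begin{corollary}\label{flow}
For every top-dimensional face $\sigma$ there is a nonsingular flow on $M$ with the following property. A surface without torus components is isotopic to one positively transverse to the flow if and only if it is taut and its class lies in $\cone(\sigma)$.
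\end{corollary}

\begin{proof}
Let $Z_0$ be fully carried by $B_\sigma$. Let $Y$ be a component of the complement of the fibered neighborhood of $B_\sigma$, with horizontal boundary $Y_-\sqcup Y_+$. For large $n$, the weights $nZ_0-Y_-+Y_+$ define a carried surface homologous to $nZ_0$. Since $\chi=e$ on carried surfaces, $\chi(Y_-)=\chi(Y_+)$. So the oriented intervals of the fibered neighborhood extend over each $Y$ to a nonsingular flow on $M$.

Every $\sigma$-surface is isotopic to a positively transverse surface, by Theorem \ref{main}. The Euler class of the normal bundle of the flow therefore equals $-x$ on $C$. It also computes the Euler characteristic of each component of any positively transverse surface. The converse now follows from Lemma \ref{calibration}.
\end{proof}

\begin{corollary}
Any finite collection of taut surfaces with classes in $\cone(\sigma)$ can be isotoped into a position in which every oriented sum of parallel copies of them is norm-minimizing and has no sphere components.
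\end{corollary}

\begin{proof}
Isotope each surface to be carried by $B_\sigma$. All their oriented sums are then carried.
\end{proof}

\end{document}
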